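\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ret}{\operatorname{ret}}
\newcommand{\wt}{\widetilde}

\title{Delocalization and diffusion of the Lorentz mirror model\\ in dimensions $d\ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the Lorentz mirror model on $\Z^d$, in which a ray of light is deflected by random mirrors of density $p$. Its evolution operator is a unitary random band matrix of band width one. For $d\ge3$ and every fixed, sufficiently small $p>0$, we prove that the ray escapes to infinity with probability at least $1-p^c$, and that an escaping ray converges to Brownian motion under diffusive scaling. This proves the delocalization conjecture for the model. Diffusion was previously known for $d\ge4$, up to a finite time depending on $p$. As a consequence, the resolvent satisfies the usual criterion for quantum diffusion in the limit of vanishing spectral parameter, at fixed disorder and in infinite volume. The proof is a multiscale analysis in which a sparse set of mirrors is resampled at each scale. This turns a trajectory into a Markov chain on the trajectories of the previous scale.
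\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Random band matrices and the mirror model}

Anderson \cite{And} asked whether a particle can travel to infinity through a frozen random medium. For weak disorder in dimensions $d\ge3$, the expected answer is that it can, and that its motion is diffusive. Random band matrices have been a main testing ground for this prediction. For Gaussian band matrices of width $W$ on a torus of side $L$, with $d\ge8$ and $W\ge L^\e$, Yang, Yau and Yin \cite{YYY} proved a weak form of delocalization. They also proved the diffusion criterion
\begin{equation}\label{criterion}
\sum_x \E|G_{0x}(E+i\eta)|^2e^{ik\cdot x}\sim\frac1{\eta+a(k)},\qquad a(k)\ \text{quadratic in }k,
\end{equation}
for $\eta\gg W^2/L^2$. The question behind that work is whether such behavior persists in dimension three, at fixed disorder, as $\eta\to0$.

For Hermitian models much has happened since. The flow method of \cite{YY} led to delocalization for all $d\ge3$ when $W\ge L^\e$ \cite{DYYY}. The preprint \cite{OAI} obtains absolutely continuous spectrum for the Anderson model at fixed weak disorder; see also \cite{YaYi}. A proof of quantum diffusion for that model has been proposed in \cite{QD}. These arguments use that a quantum wave spreads. A row of the resolvent consists of many small entries, so one random variable has little influence on it.

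The same circle of conjectures contains a model in which nothing spreads. In the mirror model of Ruijgrok and Cohen \cite{RC}, the evolution operator is a random permutation matrix with a band structure. Every row of every power has a single nonzero entry, and changing one mirror can redirect a trajectory forever. Models of this kind are the exact classical counterparts of quantum network models in symmetry class C \cite{BCC}. They are discussed alongside band matrices in \cite{Sp}.

It is conjectured that all trajectories are closed when $d=2$, and that infinite trajectories exist when $d\ge3$ and $p$ is small. Kozma and Sidoravicius \cite{KS} proved a polynomial lower bound on the escape probability in $d=2$. The closest result to ours is due to Elboim, Gloria and Hern\'andez \cite{EGH}. They proved that for $d\ge4$ the trajectories are diffusive on every time scale that is a power of $1/p$. See \cite{Lef} for a study of the conductivity, \cite{LT} for the random Lorentz gas on finite time scales, and \cite{ES} for infinite cycles in the interchange process with $d\ge5$. To our knowledge, the existence of an infinite trajectory at fixed $p>0$ was not known in any dimension.

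In this paper, we prove the conjecture for all $d\ge3$, together with an invariance principle. We do not treat $d=2$ or large $p$, and we claim no new result for Hermitian models.

\subsection{Delocalization and invariance principle}

Independently, each site of $\Z^d$ is a \emph{mirror} with probability $p$. At a mirror, the $2d$ incident edges are paired by a uniformly random perfect matching. At every other site, opposite edges are paired. We write $\omega$ for the configuration. A ray that enters a site along an edge leaves along the paired edge. Thus the edges split into \emph{trails}, each closed or bi-infinite. Let $X_t$ be the position at time $t$ of the ray that leaves the origin along a fixed edge, and let $\theta(p)$ be the probability that its trail is infinite.

\begin{theorem}[Delocalization and diffusion]\label{main}
Fix $d\ge3$. There are $p_0,c>0$ such that the following hold for every $0<p<p_0$.
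\begin{itemize}
\item[(i)] $\theta(p)\ge1-p^c$. In particular, infinite trails exist almost surely.
\item[(ii)] There is $D(p)\in(0,\infty)$ such that, conditionally on the trail being infinite, the process $(t^{-1/2}X_{\lfloor ut\rfloor})_{u\ge0}$ converges in law as $t\to\infty$ to a Brownian motion with covariance $D(p)I$.
\end{itemize}
Moreover, $pD(p)\to\frac{2d-1}{d(d-1)}$ as $p\to0$.
\end{theorem}

\subsection{Quantum diffusion}

Let $\mathcal U$ be the unitary operator on $\ell^2$ of the directed edges that moves each edge one step along its trail and multiplies by an independent uniform phase. Put $G(z)=(1-z\mathcal U)^{-1}$ for $|z|<1$. Let $x(e)$ be the tail of the edge $e$, and fix $e_0$ with $x(e_0)=0$. The following is \eqref{criterion} in the limit $\eta\to0$. The additional atom comes from the closed trails.

\begin{corollary}[Quantum diffusion]\label{cor}
Under the assumptions of Theorem \ref{main}, $\mathcal U$ almost surely has both absolutely continuous and point spectrum. If $|z|^2=1-\eta$, then for every $k\in\R^d$,
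\[
\lim_{\eta\to0}\ \eta\sum_e \E|G_{ee_0}(z)|^2\,e^{i\sqrt\eta\,k\cdot x(e)}=1-\theta(p)+\frac{\theta(p)}{1+D(p)|k|^2/2}.
\]
\end{corollary}

\subsection{Resampling}

Suppose we understand the pieces of trails that pass $L$ mirrors. Resample slightly more than a fraction $1/L$ of the mirrors. The law of the configuration does not change. A new ray follows an old trail for a geometric time, turns onto another old trail, and so on. As long as it does not revisit a resampled mirror, it is a Markov chain. We use this chain to understand pieces of length $L^{1+\fb}$, for a small $\fb>0$. There are three obstacles.

First, two old trails might travel together, and then revisits would be frequent. We carry a bound on the overlap of any two pieces. It improves at each scale because the chain is transient.

Second, the chain has a small drift, which could grow under iteration. In $d\ge3$ it averages out, provided the chain does not split into interpenetrating families of trails that rarely exchange. We exclude such families by a Poincar\'e inequality that is also carried through the induction.

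Third, each step loses a polynomial factor in probability. We recover it by repairing the configuration in a few places, running many steps, and undoing the repair. Undoing it only cuts each trail into a few pieces.

Several ideas come from earlier work. Inductions on scales for self-interacting trajectories, based on a coupling with a Markovian walk, appear in \cite{ES,EGH}. The averaging of a small drift in $d\ge3$ goes back to \cite{BK,SZ}; here it plays the role that the sum zero property plays in \cite{YYY}. Passing between scales with fresh randomness is the principle of the flow method \cite{YY,DYYY}. Replacing bad parts of the disorder and restoring them at a later scale is also done in \cite{OAI}. Our repair uses the method of conditional probabilities \cite{Be}. Besides textbook results, we use Freedman's martingale inequality \cite{Fr} and, once, the matrix Chernoff inequality \cite{Tr}.

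The paper is organized as follows. Section \ref{s:reg} states the induction hypothesis. Section \ref{s:struct} reduces the induction to three lemmas. Sections \ref{s:explore} and \ref{s:chain} construct and study the Markov chain. Section \ref{s:step} proves the induction step, and Section \ref{s:stab} proves stability under local changes. The main results are proved in Section \ref{s:main}. The initial scale is treated in Appendix \ref{s:init}.

\section{Regular configurations}\label{s:reg}

\subsection{Passages and loops}

We place the site $v$ at the point $z(v)=pv$, and measure distances in these units. The density of mirrors is then $\nu=p^{1-d}$. A \emph{step} is a move of a ray from one mirror to the next.

A \emph{passage} is a mirror together with one of its $d$ pairs of edges. A \emph{segment} $\sigma$ is a sequence of distinct consecutive passages of a trail, and $|\sigma|$ is their number. Lengths of trails are also counted in passages. Two segments are \emph{disjoint} if they have no common passage; they may still have common mirrors.

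The \emph{side rays} of a passage $a$ at $v$ are the $2d-2$ rays that leave $v$ along the edges not in $a$. Let $\ret(a)\le\infty$ be the least number of steps after which a side ray is back at $v$. A path realizing this minimum is the \emph{loop} of $a$. Given a scale $L$, we call $a$
\begin{itemize}
\item \emph{fine} if $\ret(a)>L$;
\item \emph{good} if it is fine and its trail is longer than $L$.
\end{itemize}
If $a$ is fine, the other passages at $v$ lie on trails longer than $L$. If $a$ is good, no ray from $v$ returns within $L$ steps. Then all passages at $v$ are good, and we call $v$ good.

\subsection{Scales and flights}

Fix constants $0<\delta\ll\fb\ll\fa\ll1$, each small in terms of the larger ones and of $d$. The initial scale is $L_0=p^{-1/(100d)}$. For $L\ge L_0$ we set
\begin{gather*}
T_*=L^{1-\delta},\qquad L_*=T_*(\log L)^3,\qquad R=L^{1/2+\delta},\qquad s=L^{1/2-2\delta},\\
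\zeta=L^{-1/40},\qquad \alpha=\zeta^4,\qquad \tau=\zeta L,\qquad \e=L^{-\fa},\qquad n=L^{\fb},\qquad L'=nL.
\end{gather*}
Primed quantities refer to the scale $L'$. Constants $C,c$ depend only on $d$, and $X\prec Y$ means $|X|\le L^{C\delta}Y$. A quantity is \emph{negligible} if it is $O(L^{-N})$ for every $N$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. A ball of radius $L^2$ contains at most $L^C$ sites, so union bounds over sites are harmless. Continuous parameters are handled by polynomial nets, taken in polar coordinates for frequencies.

Let $b$ be a passage on a trail longer than $L$. A \emph{flight} from $b$ with parameter $T$ chooses a direction at random and a geometric variable $j\ge1$ of mean $T$, and moves to the $j$-th good passage in that direction. It is cancelled if it takes more than $L_*$ steps or moves farther than $R$. In the regular regions defined below, cancellation has negligible probability, and we will not mention it again.

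Let $\Pi=\Pi_T$ be the transition operator of a flight. For a fine passage $a$, let $Jf(a)$ be the mean of $f$ over the other $d-1$ passages at the same mirror. On the good passages, $\Pi$ and $J$ are symmetric and stochastic. Our Markov chain flies and then turns, so its transition operator is
\[
K=\Pi J.
\]
A function on $\R^d$ is evaluated at a passage through its position. We write $e_\kappa(z)=e^{i\kappa\cdot z}$.

Condition on the origin being a good mirror, and start a flight from a uniform passage there. Let $\varphi=\varphi_T(\kappa)$ be the characteristic function of the displacement, averaged over $\omega$. By the symmetries of the lattice and the bound $R$ on the displacement, there is a number $\Delta_T$ such that
\begin{equation}\label{taylor}
\varphi_T(\kappa)=1-\Delta_TT|\kappa|^2+O(|\kappa|^4R^4).
\end{equation}

For a function $u$ on passages, $\|u\|$ is its $\ell^2$ norm. The norm and inner product over the good passages are $\|u\|_g$ and $\langle\cdot,\cdot\rangle$. The size of the smooth part of $u$ is measured by
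\[
\|u\|_s:=\sup\big\{|\langle f,u\rangle|:\ \operatorname{supp}\hat f\subset\{|\kappa|\le1/s\},\ \nu\|f\|_{L^2(\R^d)}^2\le1\big\}.
\]

\subsection{The induction hypothesis}

\begin{definition}\label{d:reg}
The configuration is \emph{$L$-regular at $x$}, with constants $(\Lambda,\Gamma,\gamma)$, if the following hold. The segments considered have length at most $L$. The segments and cubes meet $B(x,2L)$ in (R1)--(R2), and the segments meet $B(x,L)$ in (R3)--(R5).
\begin{itemize}
\item[(R1)] A cube of side $s$ contains at most $2\nu s^d$ mirrors. A segment $\sigma$, extended to the next mirror at each end, has diameter at most $\Lambda|\sigma|^{1/2}$.
\item[(R2)] If $|\sigma|\ge L^{1-2\delta}$, then at most $\gamma|\sigma|$ passages of $\sigma$ are not fine.
\item[(R3)] Two disjoint segments have at most $\alpha L$ common mirrors.
\item[(R4)] $\sum_{a\in\sigma\text{ not fine}}(\ret(a)/L)^{1/2}\le\zeta^2L$.
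\item[(R5)] For $T\in[T_*/2,2T_*]$ and $|\kappa|\le10/s$,
\[
\Big|\sum_{a\in\sigma\text{ fine}}J\big(\Pi_T-\varphi_T(\kappa)\big)e_\kappa(a)\Big|\le\e L\cdot|\kappa|\sqrt L.
\]
\item[(R6)] Let $u$ be a linear combination of indicators of disjoint segments of length at least $L^{1-2\delta}$, which lie in $B(x,L)$ and on trails longer than $L$. Then
\[
\|u\|\le\Gamma\big(\|u-Ju\|_g+\|u\|_s\big).
\]
\end{itemize}
It is \emph{strongly} $L$-regular if this holds with $\frac32\nu s^d$ in (R1), with $L^{1-3\delta}$ in place of $L^{1-2\delta}$, and with the bounds in (R3)--(R5) multiplied by $L^{-\delta}$.
\end{definition}

We will always have $\Lambda\le L^\delta$, $\Gamma\le L^{\delta/100}$ and $\gamma\le1/2$. By (R1), regularity at $x$ depends only on the configuration in $B(x,3L)$. Also by (R1), in a regular region we have $\|f\|^2\lesssim\nu\|f\|_{L^2}^2$ whenever $f$ has frequencies $O(1/s)$. In particular $\|u\|_s\lesssim\|u\|$.

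Put $\Delta_0=\frac{2d-1}{2d(d-1)}$, and let $N_0=N_0(d)$ be a large constant. We call the scale $L$ \emph{admissible} if
\begin{itemize}
\item regularity at a given point fails with probability at most $L^{-N_0}$;
\item a mirror at the origin is good with conditional probability at least $1/2$;
\item for $T\in[T_*/2,2T_*]$ and $|\kappa|\le10/s$,
\begin{equation}\label{phi}
\tfrac12\Delta_0\le\Delta_T\le2\Delta_0,\qquad\big|\varphi_T(\kappa)-(1+\Delta_TT|\kappa|^2)^{-1}\big|\le L^{-\fb/5}.
\end{equation}
\end{itemize}

The next lemma says that one site influences few passages of a segment.

\begin{lemma}\label{l:loop}
In a regular region, fix a site $y$ and a segment $\sigma$ with $|\sigma|\le L$. There are at most $C\alpha L$ passages $a\in\sigma$ such that either $a$ is fine and a side ray meets $y$ within $L$ steps, or $a$ is not fine and its loop meets $y$.
\end{lemma}

\begin{proof}
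Let $v\neq y$ be the mirror of $a$. In the first case, $v$ has another passage $b$ on one of the $2d$ segments of length at most $L$ issuing from $y$. Since $a$ is fine, $b\notin\sigma$. Removing $\sigma$ from such a segment leaves at most two segments, and (R3) applies.

In the second case, let the loop start at the passage $b\ne a$ and end at $b'$. If $b'=b$, the loop is a whole trail through $y$, disjoint from $\sigma$, and (R3) applies. If $b'\ne b$, the loop is an arc of a trail through $y$. By minimality, it is at most half of that trail if the trail is closed. So $b$ and $b'$ lie on two fixed disjoint segments of length at most $L$, on opposite sides of $y$. Again (R3) applies.
\end{proof}

\section{Main structure of the proof}\label{s:struct}

Let $L_j=L_0^{(1+\fb)^j}$. Our goal is the following.

\begin{proposition}\label{p:main}
If $p$ is small enough, then every $L_j$ is admissible. At scale $L_j$, the number $\Delta_{T_*}$ converges as $j\to\infty$ to a limit $\Delta=\Delta_0+O(p^c)$, where $c$ may depend on $\fb$.
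\end{proposition}

\subsection{Three lemmas}

\begin{lemma}[Initial scale]\label{l:init}
At $L=L_0$ the configuration is regular at $x$ w.o.p., with $\Lambda,\Gamma\le(\log L)^C$ and $\gamma=L^{-1/2}$. Moreover \eqref{phi} holds, and $\Delta_T=\Delta_0+O(L^{-1/10})$. The trail of a given edge is longer than $L$ with probability at least $1-p^{1/2}$. A mirror at the origin is good with conditional probability at least $1-p^{1/2}$.
\end{lemma}

We now define the resampling at scale $L$. Mark each site independently with probability $\rho=1/T_*$. A marked mirror is a \emph{candidate}. A candidate is \emph{active} if none of its $2d$ rays meets a candidate, including itself, within $\tau$ steps. At each active candidate, choose a new matching uniformly among those that have no pair in common with the old one. Call the result $\omega'$.

The active set is determined by the mirrors, the marks, and the matchings at the non-candidates. The update of a matching is a symmetric kernel. Hence \emph{$\omega'$ has the same law as $\omega$}. A ray of $\omega'$ that enters an active candidate leaves along a uniformly chosen side ray of its old passage.

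\begin{lemma}[Induction step]\label{l:step}
Let $L$ be admissible with constants $(\Lambda,\Gamma,\gamma)$. It has negligible probability that $\omega$ is $L$-regular at all points within distance $L^2$ of $x$, while $\omega'$ is not strongly $L'$-regular at $x$ with constants
\[
\big(\Lambda(\log L)^C,\ C\Gamma,\ \gamma+L^{-\delta/2}\big).
\]
For $T'\in[T_*'/2,2T_*']$ we have $\Delta'_{T'}=\Delta_{T_*}+O(n^{-1/3})$, and the second bound in \eqref{phi} holds at scale $L'$. The two probabilities at the end of Lemma \ref{l:init} decrease by at most $L^{-1/100}$ from $L$ to $L'$.
\end{lemma}

\begin{lemma}[Stability]\label{l:stab}
Let $\wt\omega$ be strongly $L$-regular at all points within distance $3L$ of $x$, with constants $(\Lambda,\Gamma,\gamma)$. If $\omega$ differs from $\wt\omega$ at $r\le L^{\delta/10}$ sites, then $\omega$ is $L$-regular at $x$ with constants $(Cr\Lambda,\,C\Gamma,\,\gamma+L^{-\delta/2})$.
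\end{lemma}

\subsection{Proof of Proposition \ref{p:main}}

Choose $j_0$ so that $A=(1+\fb)^{j_0}$ is much larger than $1/\delta$. Then choose $N_1$ large in terms of $A$ and $N_0$. Suppose that, at an admissible scale $L$, regularity fails with probability at most $L^{-N_1}$ and $\Lambda\le L^{\delta/2}$. This is true at $L_0$. We prove the same at $\hat L=L^A$.

By Lemma \ref{l:step} and union bounds, regularity fails at each of the next $j_0$ scales with probability at most $\hat L^CL^{-N_1}$. The changes of $\gamma$, of $\Delta_T$ and of the probability of being good are summable over all scales. The constant $\Gamma$ remains a power of $\log L$. So these scales are admissible, and it remains to restore the exponent $N_1$.

\medskip
\noindent\textbf{Step 1: Repair.} Tile $B(x,2\hat L^2)$ by cells of side $10L$. The event that $L$-regularity fails at some point of a given cell depends on $3^d$ cells. Its probability is at most $q^{2\cdot3^d}$, where $q=L^{-N_1/(4\cdot3^d)}$. Color the cells periodically with $3^d$ colors, so that no such event depends on two cells of the same color.

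Reveal the colors in turn. We keep the conditional probability of each event below $q^{2\cdot3^d-i}$ after $i$ colors. If the content of a cell would violate this for some event, we reject it and replace it by an independent sample conditioned not to do so. By Markov's inequality, a rejection has conditional probability at most $3^dq$.

At the end, the conditional probabilities are $0$ or $1$, and hence they are $0$. So the repaired configuration $\wt\omega$ is $L$-regular throughout the tiled region. There are $O(\hat L^{2d})$ cells and $N_1$ is large, so the law of $\wt\omega$ has density at most $2$ with respect to that of $\omega$. For a constant $k=k(N_1)$, more than $k$ cells are rejected with probability at most $\frac12\hat L^{-N_1}$.

\medskip
\noindent\textbf{Step 2: Resampling.} Apply the $j_0$ resamplings to both configurations, with the same marks and the same auxiliary randomness. The bound on the density is preserved. By Lemma \ref{l:step}, the final repaired configuration is w.o.p.\ strongly $\hat L$-regular at all points within $3\hat L$ of $x$.

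Suppose two configurations differ on a set $Y$. A candidate outside $Y$ whose activity differs is the first candidate on some ray from $Y$. So one resampling enlarges the set of differences by at most a constant factor. The two final configurations therefore differ at $r\le C^{j_0}kL^C\le\hat L^{\delta/10}$ sites.

\medskip
\noindent\textbf{Step 3: Undoing the repair.} By Lemma \ref{l:stab}, the final unrepaired configuration is $\hat L$-regular at $x$ with probability at least $1-\hat L^{-N_1}$. It has the law of $\omega$. Its first constant is at most $CrL^{\delta/2}(\log \hat L)^{Cj_0}\le\hat L^{\delta/2}$. This closes the induction. The convergence of $\Delta_{T_*}$ follows by summing the errors in Lemma \ref{l:step}. \qed

\section{Exploring the resampled configuration}\label{s:explore}

In Sections \ref{s:explore}--\ref{s:step}, $L$ is admissible and $\omega$ is $L$-regular at all points within distance $L^2$ of $x$. Everything we consider takes place well inside this region. In this section $\omega$ is fixed.

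Call a mirror \emph{eligible} if none of its rays returns within $\tau$ steps. Active candidates are eligible. By (R2), w.o.p.\ every segment of length $L_*$ contains an eligible candidate, and we work on this event.

We follow several rays of $\omega'$, one after the other, revealing the randomness as we need it. We put a \emph{marker} on the edge where a ray starts and on the edge where we stop following it. Occasionally we also put a marker on a mirror that is not an active candidate. The \emph{known points} are the markers and the candidates found so far.

A \emph{leg} follows a trail of $\omega$ and examines the marks at eligible mirrors, until it meets a new eligible candidate or a known point. At a new candidate we examine its rays for $\tau$ steps, stopping as soon as we find a candidate. A candidate found in this way is inactive. If none is found, we reveal the new matching. Then the next leg starts. We abandon a ray if it is about to run along an edge that has already been followed.

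We couple a leg on a trail longer than $L$ with a flight of parameter $T_*$. The flight tosses a coin of probability $\rho$ at each good passage. This coin is the mark if the mirror has not been examined, and is an independent coin otherwise. We say that a \emph{rare event} occurs on a leg if
\begin{itemize}
\item one of the independent coins succeeds; or
\item the leg ends at a new candidate that is inactive, or is reached by a passage that is not fine, or has a known point within $2L_*$ steps on a side ray.
\end{itemize}
A leg is \emph{exceptional} if it has a rare event, ends at a known point, or lies on a trail of length at most $L$.

\begin{lemma}\label{l:explore}
Consider an exploration with at most $m\le L^{5\fa}$ legs and $k$ markers.
\begin{itemize}
\item[(a)] Given the past, a leg has a rare event with probability $\prec m\zeta$.
\item[(b)] W.o.p.\ there are $O(k+\log^2L)$ exceptional legs. A ray of $t$ steps has $O(t/T_*+k+\log^2L)$ legs.
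\item[(c)] Between exceptional legs, a ray moves as the chain $K$ with $T=T_*$. If it starts on a trail longer than $L$ with no known point in the next $2L_*$ steps, then no exceptional leg precedes its first rare event.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Consider the next $L_*$ passages along the old trail, up to the first known point. Each is selected with probability at most $\rho$. By (R4), at most $\zeta L$ of them are eligible but not fine. By Lemma \ref{l:loop}, at most $Cm\alpha L$ are fine and have a known point on a side ray. At most $Cm\tau$ are within $\tau$ steps of a known point. By (R3), at most $Cm(\alpha L+\tau)$ of the good ones have been examined. Finally, an unknown candidate makes a new one inactive with probability at most $2d\tau\rho$.

(b) By (a), w.o.p.\ there are at most $\log^2L$ rare events. Call a \emph{gap} a path of $\omega$ between two known points that has at most $L_*$ steps and has not been followed. A leg that ends at a known point uses up a gap. A new known point creates at most $2d$ gaps.

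If a candidate is found without a rare event, the only gap it can create is the continuation of its leg. In that case there was a known point within $2L_*$ steps ahead of the start of the leg. So the leg starts at a marker, or follows a rare event, or follows a leg that ended at a known point.

A maximal run of legs ending at known points begins at a marker or after a rare event. Each run is followed by just one leg. Hence the number of gaps ever created is $O(k+\log^2L)$. A leg on a trail of length at most $L$ also starts at a marker, follows a rare event, or follows a leg that ended at a known point. This proves the first claim. The second follows because each new eligible mirror is a candidate with probability $\rho$.

(c) A leg that is not exceptional ends at a good active candidate, where its flight also ends. The ray then turns according to $J$, onto a trail longer than $L$ with no known point in the next $2L_*$ steps.
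\end{proof}

\section{Estimates on the Markov chain}\label{s:chain}

Fix $T\in[T_*/2,2T_*]$. The geometric weights are a mixture of uniform weights on segments. So (R5) gives $(K-\varphi)\Pi e_\kappa=\Pi J(\Pi-\varphi)e_\kappa\prec\e|\kappa|\sqrt L$. By iteration,
\begin{equation}\label{eigen}
K^i\Pi e_\kappa-\varphi(\kappa)^i\,\Pi e_\kappa\prec i\e|\kappa|\sqrt L,\qquad|\kappa|\le10/s,\quad i\le n^4,
\end{equation}
at every passage on a trail longer than $L$. By \eqref{taylor} and \eqref{phi},
\begin{equation}\label{phidecay}
|\varphi(\kappa)|\le\exp\big(-c\min\{1,T|\kappa|^2\}\big),\qquad|\kappa|\le10/s.
\end{equation}
Majorize the indicator of a ball of radius $3R$ by a function with frequencies at most $1/R$. Since $n^C\e\ll1$, we obtain for the chain $(a_i)$, from every starting point and for every $y$,
\begin{equation}\label{heat}
\P\big(|z(a_i)-y|\le3R\big)\prec(1+i)^{-3/2},\qquad i\le n^2.
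\end{equation}

The error in \eqref{eigen} grows linearly in $i$. We now show that, after a small correction to $\varphi$, most of it cancels. Fix a Schwartz function $\psi$ whose Fourier transform equals $1$ for $|\kappa|\le2$ and vanishes for $|\kappa|\ge4$. Put $\psi_y=s^{-d}\psi((\cdot-y)/s)$ and
\[
[u]:=\sup_y\ \nu^{-1}|\langle\psi_y,u\rangle|.
\]
Suprema are taken over the regular region, which we shrink by the range of the operators without comment.

\begin{lemma}[Mixing]\label{l:mix}
Let $m_0=\lceil L^\delta\rceil$. Up to a negligible multiple of $\|u\|_\infty$,
\[
\|K^{2m_0}u\|_\infty\prec\max_{1\le j\le m_0}[K^ju].
\]
\end{lemma}

\begin{proof}
We first show that, for $u$ supported in a ball of radius $L/2$,
\begin{equation}\label{gap}
\|J\Pi u\|_g\le(1-c\Gamma^{-2})\|u\|_g+C\Gamma\|\Pi u\|_s.
\end{equation}
Put $w=\Pi u$. Cut the trails longer than $L$ into segments of length between $L^{1-2\delta}$ and $2L^{1-2\delta}$. Let $\bar w$ be constant on each segment, equal to the mean of $w$ over its good passages. The kernel of $\Pi$ has total variation $O(1/T)$, so $\|w-\bar w\|_g\lesssim L^{-\delta}\|u\|_g$. Applying (R6) to $\bar w$ gives
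\[
\|w\|_g\lesssim\Gamma\big(\|w-Jw\|_g+\|w\|_s+L^{-\delta}\|u\|_g\big).
\]
The eigenvalues of $J$ are $1$ and $-1/(d-1)$. Hence $\|Jw\|_g^2\le\|w\|_g^2-c\|w-Jw\|_g^2$. Distinguishing the cases $\|w\|_g\le\frac12\|u\|_g$ and $\|w\|_g>\frac12\|u\|_g$ gives \eqref{gap}.

Let $\pi$ be the law of the chain after $m_0$ transitions from a passage $a$. The law evolves by $J\Pi$, and a probability vector has $\|\cdot\|_s\lesssim(\nu s^d)^{-1/2}$. Since $(1-c\Gamma^{-2})^{m_0}$ is negligible, \eqref{gap} gives $\|\pi\|_g\prec(\nu R^d)^{-1/2}$.

Next, let $R_1=m_0R$ and $h(z)=\exp\big(-\sqrt{1+|z-z(a)|^2/R_1^2}\big)$, cut off smoothly where it is negligible. Commuting $h$ with $\Pi$ produces a relative error $O(L^{-\delta})$. If $f$ has frequencies at most $1/s$, then $hf$ is reproduced by convolution with $\psi_0$, up to a negligible error. Hence $\|hv\|_s\lesssim(\nu R_1^d)^{1/2}[v]$, up to a negligible multiple of $\|v\|_\infty$. Iterating \eqref{gap} with the weight $h$ gives
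\[
\|hK^{m_0}u\|_g\prec(\nu R^d)^{1/2}\max_{1\le j\le m_0}[K^ju].
\]
Finally $K^{2m_0}u(a)=\langle\pi,K^{m_0}u\rangle$, and $h\gtrsim1$ on the support of $\pi$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

The next lemma uses the randomness of $\omega$.

\begin{lemma}[Averaging]\label{l:avg}
For $|\kappa|\le10/s'$ there is a deterministic number $\wt\varphi$, with $\wt\varphi-\varphi\prec\e|\kappa|\sqrt L$, such that the following holds. On the event that $\omega$ is regular, w.o.p.\ the function $r=(K-\wt\varphi)\Pi e_\kappa$ satisfies
\[
\|K^jr\|_\infty\prec(1+j)^{-3/4}\,\e|\kappa|\sqrt L,\qquad0\le j\le n^2.
\]
\end{lemma}

\begin{proof}
Write $\eta=\e|\kappa|\sqrt L$. Choose $\wt\varphi$ so that the stationary field $\bar e_\kappa Kr$ has mean zero on the good passages. This is possible because $\bar e_\kappa K\Pi e_\kappa=1+O(|\kappa|R)$ and $|\kappa|R\ll1$. We always have $(K-\varphi)\Pi e_\kappa=O(|\kappa|R)$, and we have \eqref{eigen} outside an event of probability $L^{C-N_0}$. Hence $\wt\varphi-\varphi\prec\eta$, and $r\prec\eta$ in a regular region.

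Let $h$ be the function with Fourier transform $\varphi^{j-1}\hat\psi_y$. By \eqref{eigen}, $(J\Pi)^j\psi_y-J\Pi h\prec j\e s^{-d}$. Both terms are negligible at distance more than $(j+1)R$ from $y$. Therefore
\[
\nu^{-1}\langle\psi_y,K^jr\rangle=\nu^{-1}\langle h,Kr\rangle+O(n^C\e\eta).
\]

Split the sum $\langle h,Kr\rangle$ into blocks of side $RL^\delta$. Multiply the contribution of a block by the indicator that (R1), (R2) and (R5) hold within distance $RL^\delta$ of it. The indicator is $1$ in a regular region. By (R1), the resulting variables have a finite range of dependence, measured in blocks. The variable for the block $B$ is $\prec\nu R^d\eta\sup_B|h|$. Its mean is smaller than this by a factor $L^{C-N_0}$, by the choice of $\wt\varphi$.

Since $h$ has frequencies at most $4/s$, \eqref{phidecay} gives
\[
\sum_B\sup_B|h|^2\prec R^{-d}\|h\|_{L^2}^2\prec R^{-2d}j^{-d/2}.
\]
Hoeffding's inequality now shows that w.o.p.\ $[K^jr]\prec j^{-3/4}\eta$. For $j\ge4m_0$, apply Lemma \ref{l:mix} to $K^{j-2m_0}r$. For smaller $j$, the claim follows from $r\prec\eta$.
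\end{proof}

\section{The induction step: proof of Lemma \ref{l:step}}\label{s:step}

All statements in this section hold w.o.p. We prove them for given starting edges and take a union bound. We write $\sigma'$ for a segment of $\omega'$ with $|\sigma'|\le L'$. By Lemma \ref{l:explore}, it consists of $\prec n$ legs, each a segment of $\omega$. It is a concatenation of $O(\log^2L)$ trajectories of the chain and $O(\log^2L)$ exceptional legs.

\subsection{Diameter and overlap}

The bound on the number of mirrors in (R1) is Chernoff's inequality. Let $\beta=\Pi z-z$ be the mean displacement of a flight. Differentiating \eqref{eigen} at $\kappa=0$ gives $K\beta\prec\e\sqrt L$. The process $z(a_i)+\beta(a_i)$ has increments $O(\Lambda\sqrt{L_*})$, with conditional mean $K\beta(a_i)$. By Azuma's inequality and Lemma \ref{l:explore}(b), a segment of $\omega'$ of length $t\ge T_*$ has diameter at most $\Lambda(\log L)^C\sqrt t$. For $t<T_*$, apply (R1) to each of its $O(\log^2L)$ legs. This proves (R1).

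For (R3) we use Khas'minskii's lemma. It says that if a nonnegative additive functional of a Markov chain has increments and mean at most $A$, from every starting point, then it exceeds $CkA$ with probability at most $2^{-k}$.

Explore two disjoint segments of $\omega'$. Let $W(y)$ be the number of legs of the first that start within $3R$ of $y$. By \eqref{heat} and Khas'minskii's lemma, $W\prec1$. For the chain along the second segment, \eqref{heat} gives
\[
\sum_i\E\,W(z(a_i))\prec\sum_i\min\{1,\,n(1+i)^{-3/2}\}\prec n^{2/3}.
\]
So $\prec n^{2/3}$ pairs of legs can meet. Each pair has at most $\alpha L$ common mirrors. The overlap is therefore $\prec n^{2/3}L^{9/10}$, which is less than $(L')^{9/10-\delta}$.

\subsection{Loops}

We prove (R4). Explore $\sigma'$, together with $L'$ further steps on each side. We may ignore the $\prec n$ passages at candidates. Unless stated otherwise, the words fine and loop refer to $(\omega,L)$.

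If the loop of a passage that is not fine contains no candidate, then it survives in $\omega'$. The weight of that passage in (R4) then drops by at least a factor $n^{1/2}$. Such passages contribute $\prec n^{1/2}\zeta^2L$.

Call a passage \emph{broken} if it is not fine and its loop contains a candidate. On a segment of $\omega$, the mean number of broken passages is at most $\rho\sum\ret(a)\prec\zeta^2L$. By Lemma \ref{l:loop}, one mark accounts for at most $C\alpha L$ of them. By Bernstein's inequality, $\sigma'$ has $\prec\zeta^2L'$ broken passages. In the same way, it has $\prec\zeta^{9/4}L'$ broken passages with $\ret(a)\le\zeta^{1/2}L$, and we may ignore these.

Call a passage $a\in\sigma'$ \emph{late} if
\begin{itemize}
\item $\ret(a)>\zeta^{1/2}L$ in $\omega$, and the mirror of $a$ occurs only once on its leg;
\item some side ray returns in $\omega'$ within $L'$ steps, but not before meeting an eligible candidate.
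\end{itemize}
A fine passage that is not late is fine for $(\omega',L')$. A remaining broken passage that is not late is either fine for $(\omega',L')$ or has a loop of length at most $L_*$ in $\omega'$. Its new weight is at most $n^{-1/2}$. So the passages that are not late contribute $\prec n^{1/2}\zeta^2L+\zeta^{9/4}L'$. This is enough for the strong form of (R4), provided that at most $\zeta^{5/2}L'$ passages are late.

Fix a large constant $k$. Repeat the following $k$ times. Choose a uniform index in $[1,L']$ and a side ray of the corresponding passage $a$, if there is one. Put a marker on its mirror $v$, and follow the side ray for $L'$ steps. We claim that, given the past, the probability that this ray makes $a$ late is $\prec n^C\zeta^{11/4}$. The $k$-th moment of the fraction of late passages then gives the required bound.

By (R3), with probability $\prec n^C\alpha$ the mirror $v$ has a passage outside its own leg that lies on an explored leg or within $L$ steps of a known point. We count this case as late. Otherwise the side ray is unexplored, and no known point other than $v$ lies in its first $L$ steps.

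Suppose $a$ is not fine. By (R4), such passages with $\ret(a)>\zeta^{1/2}L$ have frequency $\prec\zeta^{7/4}$. If the ray ends its first leg at a new candidate, it can reach a known point only after a rare event. That has probability $\prec n^2\zeta$, which gives the claim.

Suppose $a$ is fine. We show that the ray reaches $v$, or any point known before it started, with probability $\prec n^C\alpha$. To reach such a point, it must run inward along one of the old segments $\Sigma$ of length at most $L/2$ issuing from that point. Its first leg meets none of these, apart from the one along which it leaves $v$.

By (R3), with probability $1-O(n^C\alpha)$, no leg finds a candidate on $\Sigma$ whose passage in $\Sigma$ lies outside the next $L_*$ passages of that leg. On this event, the ray first enters $\Sigma$ from the far end. Each leg advances at most $L_*$ steps beyond the deepest passage of $\Sigma$ reached so far. A leg that starts on $\Sigma$ and follows it must start at a revisited point, at an inactive candidate, or at a candidate reached by a passage that is not fine. By Lemma \ref{l:explore}(b), there are $O(\log^2L)$ such legs. Since $L_*\log^2L\ll L$, the ray does not reach the inner end of $\Sigma$. This proves the claim, and hence (R4).

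\subsection{Fine passages}

We next show that
\begin{equation}\label{disc}
\#\{a\in\sigma':\ a\text{ is fine for exactly one of }(\omega,L)\text{ and }(\omega',L')\}\prec n\zeta L'.
\end{equation}
A candidate lies within $\tau$ steps of at most $2d\tau$ mirrors. By Bernstein's inequality, a segment of $\omega$ of length at most $L$ has $\prec\tau$ passages whose mirror is a candidate or is within $\tau$ steps of one. At every other mirror, returns of length at most $\tau$ are the same in $\omega$ and $\omega'$. So a disagreement requires $\tau<\ret(a)\le L$ in $\omega$, or $\tau<\ret(a)\le L'$ in $\omega'$. Now \eqref{disc} follows from (R4) at the two scales.

If $|\sigma'|\ge(L')^{1-3\delta}$, then $\sigma'$ has $O(|\sigma'|/T_*)$ legs. The legs shorter than $L^{1-2\delta}$ therefore make up a fraction $O(L^{-\delta})$ of $\sigma'$. Applying (R2) to the other legs and using \eqref{disc}, we obtain the strong form of (R2).

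\subsection{Displacements}

Let $T'\in[(L')^{1-4\delta},2T_*']$, and let $\Pi'$ be the flight with parameter $T'$ for $(\omega',L')$. Such a flight stops at each good passage with probability $1/T'$. Define $T$ and $\vartheta$ by
\[
1-1/T=(1-\rho)(1-1/T'),\qquad\vartheta=T/T'.
\]
If we stop the chain of Section \ref{s:explore} in the same way, its transition operator is
\[
\mathcal P=\sum_{i\ge0}\vartheta(1-\vartheta)^iK^i\Pi,\qquad\Pi=\Pi_T.
\]
We claim that, for $|\kappa|\le10/s$,
\begin{equation}\label{sample}
\sum_{\substack{a\in\sigma'\\ \text{fine for }(\omega',L')}}J(\Pi'-1)e_\kappa(a)-\sum_{\substack{a\in\sigma'\\ \text{fine for }(\omega,L)}}J(\mathcal P-1)e_\kappa(a)\ \prec\ \e^2L'\cdot|\kappa|\sqrt{L'}.
\end{equation}

To see this, explore $\sigma'$ and take $M=\lceil\e^{-4}\rceil$ samples. Each sample consists of a uniform index in $[1,L']$, a side ray of that passage, and stopping coins along the ray. We couple the ray with the chain, and abandon it at its first exceptional leg.

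Given $\omega'$, Hoeffding's inequality shows that the sample mean estimates the first sum within the stated error. By Azuma's inequality, the sample mean of the coupled chains estimates the second sum within the same error. A sample and its chain agree unless one of the following occurs:
\begin{itemize}
\item the passage is at a candidate, or is counted in \eqref{disc};
\item it is fine and a known point lies on its side ray;
\item there is a rare event;
\item a stopping coin succeeds at a passage counted in \eqref{disc}.
\end{itemize}
By Lemmas \ref{l:loop} and \ref{l:explore}, these have probability $\prec(Mn)^C\zeta\ll1/M$. So they affect $O(\log^2L)$ samples, and \eqref{sample} follows.

Now let $|\kappa|\le10/s'$, and take $\wt\varphi$ and $r$ from Lemma \ref{l:avg}. Then
\[
K^i\Pi e_\kappa=\wt\varphi^{\,i}\,\Pi e_\kappa+\sum_{j<i}\wt\varphi^{\,i-1-j}K^jr.
\]
Put $\wt\chi=\vartheta/(1-(1-\vartheta)\wt\varphi)$. Since $|\wt\varphi-\varphi|\ll\vartheta$, we have $|\wt\chi|\lesssim1$ and
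\begin{equation}\label{gain}
\mathcal Pe_\kappa-\wt\chi\,\Pi e_\kappa\prec n^{1/4}\e|\kappa|\sqrt L=n^{-1/4}\e|\kappa|\sqrt{L'}.
\end{equation}
By (R5) on each leg,
\[
\sum_{a\in\sigma'\text{ fine}}J(\Pi-\varphi)e_\kappa(a)\prec n^{-1/2}\e L'|\kappa|\sqrt{L'}.
\]
Together with \eqref{sample} and \eqref{disc}, this proves (R5) at scale $L'$ with $\wt\chi\varphi$ in place of $\varphi'$, and with an error $\prec\e n^{-1/4}+\e^2$ in place of $\e'$. This error is much less than $\e'(L')^{-\delta}$.

It remains to identify $\varphi'$. Suppose the origin is a good mirror of $\omega$. Put a marker on it and follow its $2d$ rays. By Lemma \ref{l:explore}(a),(c), it is good for $(\omega',L')$ except with probability $\prec n^2\zeta$. In the same way, if the trail of an edge is longer than $L$ in $\omega$, then it is longer than $L'$ in $\omega'$ except with probability $\prec n^2\zeta$. This proves the last sentence of Lemma \ref{l:step}.

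Being good at scale $L'$ is less likely than being good at scale $L$. So the two conditionings that define $\varphi$ and $\varphi'$ differ by $\prec n^2\zeta$. Couple one flight from the origin with the chain as above, and average \eqref{gain}. We get
\[
\varphi'-\wt\chi\varphi\prec(\e n^{-1/4}+\e^2)|\kappa|\sqrt{L'}.
\]
This completes the proof of the strong form of (R5).

By \eqref{taylor}, the last estimate also gives
\[
\varphi'(\kappa)-(1+\Delta_TT'|\kappa|^2)^{-1}\prec1/n,\qquad|\kappa|\le10/s'.
\]
Compare this with \eqref{taylor} at scale $L'$, at $|\kappa|=n^{-1/4}(T')^{-1/2}$. We find $\Delta'_{T'}-\Delta_T\prec n^{-1/2}$. Since $T/T_*-1\prec1/n$, coupling the two geometric variables gives $\Delta_T-\Delta_{T_*}\prec1/n$. The claims on $\Delta'_{T'}$ and \eqref{phi} follow.

\subsection{The Poincar\'e inequality}

Let $u$ be as in the strong form of (R6) for $\omega'$. We may assume that its segments have length between $t'=(L')^{1-3\delta}$ and $2t'$.

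Cut these segments into legs. Discard the passages at candidates, the legs shorter than $L^{1-2\delta}$, and the legs on old trails of length at most $L$. This discards a fraction $O(L^{-\delta})$ of each segment. What remains is a function $\bar u$ of the form required in (R6) for $\omega$, except for the size of its support.

Take a smooth partition of unity $\sum\chi_i^2=1$ on the scale $L/10$. Evaluate $\chi_i$ at the start of each leg, and apply (R6) to $\chi_i\bar u$. The errors from the variation of $\chi_i$ have relative size $O(R/L)$. By duality, the squares of the smooth norms add up to $O(\|\bar u\|_{s/2}^2)$ within the same error. By \eqref{disc}, the two notions of good passage differ on a fraction at most $L^{-\delta}$ of each segment. Therefore
\begin{equation}\label{poinc}
\|u\|\lesssim\Gamma\big(\|u-Ju\|_g+\|u\|_{s/2}+L^{-\delta/2}\|u\|\big),
\end{equation}
where from now on good refers to $(\omega',L')$.

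It remains to replace $s/2$ by $s'$. Take $T'=(L')^{1-7\delta/2}$, and put
\[
\Phi=\frac{\vartheta\varphi}{1-(1-\vartheta)\varphi}.
\]
This is the characteristic function of a probability measure, which has negligible mass beyond distance $n^2R$. By \eqref{sample}, \eqref{eigen} and (R5), on each segment $\sigma'$ of $u$,
\[
\sum_{a\in\sigma'\text{ good}}\big(J\Pi'-\Phi(\kappa)\big)e_\kappa(a)\prec n^C\e|\sigma'|,\qquad|\kappa|\le10/s.
\]
Let $h$ have frequencies at most $2/s$, so that $h=\int h(y)\psi_y\,dy$. Apply the last bound to each $\psi_y$ with $y$ within $2n^2R$ of $\sigma'$; the other $y$ contribute negligibly. The Cauchy--Schwarz inequality and (R1) then give
\[
\langle J\Pi'h-\Phi(-i\nabla)h,\,u\rangle\prec n^C\e\,\sqrt\nu\,\|h\|_{L^2}\|u\|.
\]

By \eqref{phidecay}, $|\Phi|\le1/2$ for $1/s'\le|\kappa|\le2/s$. So a function $f$ with frequencies in this range can be written as $f=h-\Phi(-i\nabla)h$, with $\|h\|_{L^2}\le2\|f\|_{L^2}$. Up to the last error,
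\[
\langle f,u\rangle=\langle h,\,u-\Pi'Ju\rangle.
\]
A flight leaves its segment with probability $O(T'/t')$ on average over the segment. Hence
\[
\|u-\Pi'Ju\|_g\le\|u-Ju\|_g+CL^{-\delta/4}\|u\|.
\]
We conclude that $\|u\|_{s/2}\lesssim\|u\|_{s'}+\|u-Ju\|_g+L^{-\delta/4}\|u\|$. Inserting this in \eqref{poinc} and using $\Gamma\le L^{\delta/100}$ proves (R6). This completes the proof of Lemma \ref{l:step}. \qed

\section{Stability: proof of Lemma \ref{l:stab}}\label{s:stab}

A segment of $\omega$ consists of $O(r)$ segments of $\wt\omega$, which we call pieces, and $O(r)$ passages at changed sites. This gives (R1) and (R3).

By Lemma \ref{l:loop}, all but $O(r\alpha L)$ passages of a piece are of one of two kinds. Either the passage is fine in $\wt\omega$ and its side rays are unchanged for $L$ steps, or it is not fine and its loop survives in $\omega$. In both cases it is fine in $\omega$ exactly when it is fine in $\wt\omega$, and its weight in (R4) does not increase. This gives (R4). It also gives (R2), because pieces shorter than $L^{1-3\delta}$ make up a fraction $O(rL^{-\delta})$ of the segment.

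Along an unchanged side ray, $O(r\alpha L)$ passages change their status. So the flight is altered with probability $\prec r\alpha$. Each term in (R5) is $\prec|\kappa|\sqrt L$. Summing the strong form of (R5) over the pieces gives (R5).

Let $u$ be as in (R6) for $\omega$. Call a trail of $\wt\omega$ \emph{short} if it has length at most $L$ and meets a changed site. There are $O(r)$ short trails. Every piece of $u$ lies on a short trail or on a trail longer than $L$. Let $\wt u$ be the restriction of $u$ to the pieces that have length at least $L^{1-3\delta}$ and do not lie on short trails.

Consider a piece of length at least $L^{1-3\delta}$ on a short trail. By (R2) and (R3), at least a quarter of its passages are good in $\omega$ and have no other passage of a short trail at their mirror. There we use $|u|\le|u-Ju|+|Ju|$. By (R3), the mirrors of short trails make up a fraction $\prec r\alpha$ of every other segment of $u$. Hence
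\[
\|u-\wt u\|\lesssim\|u-Ju\|_g+L^{-\delta/3}\|u\|.
\]
On each piece of $\wt u$, the good passages of the two configurations differ on a fraction $\prec r\alpha$. So the strong form of (R6) for $\wt u$ gives (R6) for $u$, with constant $C\Gamma$. \qed

\section{Proof of the main results}\label{s:main}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{p:main} and Lemmas \ref{l:init} and \ref{l:step},
\[
\theta(p)\ge1-p^{1/2}-\sum_jL_j^{-1/100}\ge1-p^c.
\]
This proves (i), since the existence of an infinite trail is a translation invariant event. Call a mirror \emph{perfect} if it is good at every scale. In the same way, a mirror is perfect with conditional probability at least $1-p^c$.

\medskip
\noindent\textbf{The frequency of perfect mirrors.} The configuration seen from a ray with a uniform initial direction is an invertible measure-preserving system. Fix $L$. By Birkhoff's theorem, the frequency in time of mirrors that are good at scale $L$ exists along every infinite trail. It is the same in the two directions.

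We claim that all infinite trails have the same frequency. We use a local modification, as in \cite{LS}. Suppose that, with positive probability, two infinite trails with different frequencies meet a given box. Take the half of the first before it enters the box, and the half of the second after it last leaves. We can choose the matchings in the box so that these halves are joined. This changes the status of only finitely many mirrors. So, with positive probability, some trail has different frequencies in its two directions, which is a contradiction.

By ergodicity, the common frequency is deterministic. Letting $L\to\infty$, we see that perfect mirrors have frequency
\[
\varkappa=\P(\text{the origin is a perfect mirror})/\theta(p)=p\,(1+O(p^c))
\]
along every infinite trail.

\medskip
\noindent\textbf{The invariance principle.} Given a large $t$, choose $L=L_j$ with $L_{j+1}\le pt<L_{j+2}$. Put $i_t=pt/T_*$, so that $n\le i_t\le n^3$. We realize $X$ as the ray in the resampled configuration $\omega'$.

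With probability tending to one, $\omega$ is regular at all points within $L^2$ of the origin. Let $\mathcal A$ be the event that the initial trail of $\omega$ is longer than $L$. By Lemma \ref{l:explore}, on $\mathcal A$ the ray follows the chain for $n^4$ legs, with probability tending to one. The event $\mathcal A$ has probability $\theta(p)+o(1)$, and on it the trail of $\omega'$ is longer than $L'$ with probability tending to one. Hence $\mathcal A$ differs from the event that the trail of $\omega'$ is infinite by an event of vanishing probability.

Apply \eqref{eigen} and \eqref{taylor} with $\kappa$ of order $(pt)^{-1/2}$. The displacement of the chain over $\lfloor ui_t\rfloor$ legs, divided by $\sqrt{pt}$, converges to a centered Gaussian vector with covariance $2\Delta uI$. The convergence is uniform in the starting passage, and locally uniform in $u$. By the Markov property and Aldous' tightness criterion, the rescaled chain converges to Brownian motion. A single leg has diameter at most $R=o(\sqrt{pt})$.

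By the law of large numbers, $\lfloor ui_t\rfloor$ legs contain $upt(1+o(1))$ passages that are good for $(\omega,L)$. By \eqref{disc}, this count changes by $o(t)$ if we count the good passages of $(\omega',L')$ instead. By stationarity, it changes by a further $o(t)$, in probability, if we count the perfect mirrors of $\omega'$. So at time $ut$ the ray has completed $(\varkappa/p+o(1))ui_t$ legs. Returning to lattice units, we obtain (ii) with
\[
D(p)=2\Delta\varkappa/p^2=(2\Delta_0+o(1))/p.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
On an infinite trail, $\mathcal U$ is unitarily equivalent to a direct sum of two shifts. On a closed trail it is a finite matrix. Both kinds of trail occur almost surely.

Expand $G(z)=\sum_{t\ge0}z^t\mathcal U^t$ and average over the phases. Terms with different $t$ are orthogonal, so
\[
\E|G_{ee_0}(z)|^2=\sum_{t\ge0}(1-\eta)^t\,\P(\text{the ray is on }e\text{ at time }t).
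\]
A closed trail is bounded, so closed trails contribute $1-\theta(p)$ to the limit. By Theorem \ref{main}, infinite trails contribute $\theta(p)\int_0^\infty e^{-u-uD(p)|k|^2/2}\,du$.
\end{proof}

\appendix
\section{The initial scale: proof of Lemma \ref{l:init}}\label{s:init}

Here $L=L_0=p^{-1/(100d)}$. The \emph{kinetic walk} meets a new independent mirror with probability $p$ at each site. Its steps have geometric lengths of mean $1$ in our units. Each new direction is uniform among the $2d-1$ directions that do not reverse the ray.

Consecutive directions have correlation $1/(2d-1)$. So the asymptotic variance per step and per coordinate is
\[
\frac1d\Big(2+\frac1{d-1}\Big)+O(p)=2\Delta_0+O(p).
\]
After a geometric number of steps with mean $T$, the characteristic function of the walk is $(1+\Delta_0T|\kappa|^2)^{-1}+O(L^{-1/3})$ for $|\kappa|\le10/s$. It depends on the initial direction only through a term $O(|\kappa|)$.

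\medskip
\noindent\textbf{Coupling.} Follow rays in the unexplored lattice, revealing each site when it is first reached. Couple them with kinetic walks, which use independent coins at sites already revealed. A step is rare if one of these coins succeeds, or if the new mirror lies on a second lattice line through a known mirror or starting point.

Two lines cross at most once. So, in an exploration of $m\le L^3$ steps, each step is rare with conditional probability $O(mp)$. There is no rare step with probability at least $1-p^{2/3}$, and w.o.p.\ there are at most $\log^2L$ rare steps.

A step can close a cycle only by joining two known points on a line that were not yet joined along it. A rare step or a new starting point creates $O(1)$ such pairs, and other steps do not increase their number. So, with boundedly many starting points, the explored graph has $O(\log^2L)$ independent cycles. Each ray is a concatenation of $O(\log^2L)$ kinetic trajectories and single steps. This gives (R1) with $\Lambda=(\log L)^C$, and the two probabilities in the lemma.

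\medskip
\noindent\textbf{Conditions (R2)--(R5).} Two disjoint segments with $k$ common mirrors span at least $k-1$ independent cycles. This proves (R3).

Next, explore a segment and all its side rays for $L$ steps. In the union of the segment and the loops of its passages, every vertex has degree at least two, apart from the two ends. A passage that is not fine is at a vertex of degree at least three, unless it is an end. So a segment has $O(\log^2L)$ passages that are not fine. This proves (R2) and (R4).

It follows that a flight agrees with the kinetic walk except with probability $O(L^{-1/2})$. This gives \eqref{phi}, and, by \eqref{taylor}, the estimate on $\Delta_T$. Sampling $\lceil\e^{-4}\rceil$ side rays as in the proof of \eqref{sample} gives (R5).

\medskip
\noindent\textbf{Condition (R6).} Put $A=(\log L)^3$ and tile space by cubes $Q$ of side $A$. Let $U(v)$ be the mean of $u$ over the passages at $v$, and let $U_Q$ be the mean of $U$ over the mirrors of $Q$. The function $u$ jumps only at the ends of its segments, and these have few passages that are not good. Hence, with $v\sim v'$ denoting consecutive mirrors on a line,
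\[
\|u-U\|^2+\sum_{v\sim v'}|U(v)-U(v')|^2\lesssim\mathcal E:=\|u-Ju\|_g^2+L^{-1/2}\|u\|^2.
\]

W.o.p.\ each lattice line through $Q$ has between $A/2$ and $2A$ mirrors in $Q$. So $U$ is close to its average along each such line, with total squared error $O(A^2\mathcal E)$.

In a coordinate plane of $Q$, the rows and columns, joined by the mirrors, form a random bipartite graph of mean degree $A$. Its expected Laplacian has spectral gap $A$, and each edge contributes a positive matrix of norm $2$. By the matrix Chernoff inequality \cite[Theorem 1.1]{Tr}, the gap is at least $A/2$ except with probability $O(Ap^{-1}e^{-cA})$.

Thus the $d$ functions on $Q$ given by the line averages are close to each other. The $i$-th of them is constant in direction $i$, so all of them are close to a constant. We obtain
\begin{equation}\label{cubes}
\sum_Q\sum_{a\in Q}|u(a)-U_Q|^2\lesssim A^C\mathcal E.
\end{equation}

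Let $j=\lceil L^{1-3\delta}\rceil$. Let $N(Q,Q')$ count the oriented passages in $Q$ that are in $Q'$ after $j$ steps and stay within distance $R$ of $Q$. Changing one site changes this count by $O(j)$. Only $O(\nu R^d/p)$ sites matter, and each is a mirror with probability $p$. By Freedman's inequality, w.o.p.\ the count is within $j(\nu R^d)^{1/2}\log^2L$ of its mean. By the coupling above,
\[
N(Q,Q')=2d\nu A^d\big(P(Q'-Q)+O(p^{1/3})\big),
\]
where $P$ is the transition kernel between cubes for $j$ steps of the kinetic walk from a uniform start. From the characteristic function of that walk, $1-\hat P(\kappa)\gtrsim\min\{1,j|\kappa|^2\}$ for $\kappa\in[-\pi/A,\pi/A]^d$.

The values of $u$ at two passages $j$ steps apart agree, except on a fraction $O(L^{-\delta})$ of each segment. With \eqref{cubes}, this gives
\[
\nu A^d\sum_{Q,Q'}P(Q'-Q)\,|U_Q-U_{Q'}|^2\lesssim A^C\mathcal E+L^{-\delta}\|u\|^2.
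\]
Let $f$ be the part of the step function $(U_Q)$ with frequencies $|\kappa|\le1/s$. Since $j\ge s^2$, Plancherel's theorem and \eqref{cubes} give
\[
\|(u-f)\mathbf 1_{\operatorname{supp}u}\|^2\lesssim A^C\mathcal E+L^{-\delta}\|u\|^2,\qquad\nu\|f\|_{L^2}^2\lesssim\|u\|^2.
\]
Finally, $\|u\|^2\lesssim\|u\|_g^2=\langle f,u\rangle+\langle u-f,u\rangle$. This proves (R6) with $\Gamma=(\log L)^C$. \qed

\end{document}
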